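\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Problem}[Lemma]{Inverse problem}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}

\title[Determination of an anisotropic planar body]{Determination of a smooth anisotropic planar elastic body from its Dirichlet-to-Neumann map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{inverse problems, elastic waves, anisotropy, slowness curve, Carleman estimates}

\begin{document}

\begin{abstract}
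We prove that the dynamical Dirichlet-to-Neumann map on any open part of the boundary determines the density and all six elastic moduli of a smooth planar body. The only hypothesis is an explicit algebraic condition on the Christoffel matrix, imposed pointwise on one of the two media being compared. It holds for an open and dense set of the media whose $qP$ speed is separated from the $qS$ speed. We assume no analyticity, smallness or material symmetry, and nothing about the rays. The coefficients are determined in Euclidean coordinates, with no gauge freedom.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the recovery of a fully anisotropic elastic medium from waves generated and recorded on its surface. We prove global uniqueness for smooth media in the plane. The proof compares two media through a partial isometry that intertwines their wave groups. Near the edge of the region where the media are known to agree, this operator moves supports only a little. That allows us to test the difference of the media against exponentially weighted wave packets.

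The question comes from geophysics. In an anisotropic body the fastest ($qP$) waves follow the geodesics of a Finsler metric. De Hoop, Ilmavirta, Lassas and Saksala \cite{dHILS} showed that travel times from a dense set of interior sources determine this metric up to isometry, and proposed their theorem as a step towards the inverse problem for the elastic wave equation itself. In that problem there are no interior sources, and one asks for the density and the stiffness tensor at each point.

\subsection{Main results}

Let $\Omega\subset\R^2$ be a bounded connected open set with smooth boundary. A \emph{medium} is a pair $(\rho,c)$, smooth on $\overline\Omega$, where $\rho>0$, $c_{ijk\ell}=c_{jik\ell}=c_{k\ell ij}$, and the form $c(E,E')=\sum c_{ijk\ell}E_{ij}E'_{k\ell}$ is positive definite on real symmetric matrices. All products of complex vectors and matrices are bilinear. Put $Au=-\operatorname{div}(c\nabla u)$.

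Let $S\subset\p\Omega$ be open and nonempty. For $f\in C_0^\infty((0,\infty)\times S;\R^2)$ let $u$ solve $(\rho\p_t^2+A)u=0$ with boundary value $f$ and zero initial data. The \emph{Dirichlet-to-Neumann map} $\Lambda^S_{\rho,c}$ sends $f$ to the traction of $u$ on $(0,\infty)\times S$.

\begin{Problem}
Does $\Lambda^S_{\rho,c}$ determine $\rho$ and $c$?
\end{Problem}

The Christoffel matrix $\Gamma(x,p)$ is defined by $q'\cdot\Gamma q=\rho^{-1}c(q'\otimes p,q\otimes p)$. We write
\[
T=\operatorname{tr}\Gamma,\qquad D=\det\Gamma,\qquad \Delta=T^2-4D .
\]
These are binary forms in $p$ of degrees $2$, $4$ and $4$.

\begin{Definition}
A medium is \emph{nondegenerate at} $x$ if the form $D(x,\cdot)\Delta(x,\cdot)$ has eight distinct roots in $\C P^1$. It is \emph{admissible} if the points of $\Omega$ at which it is nondegenerate form a connected dense set.
\end{Definition}

\begin{Theorem}\label{Th:DN}
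Let $(\rho_1,c_1)$ be admissible, and nondegenerate at some point of $S$. Let $(\rho_2,c_2)$ be any medium. If $\Lambda^S_{\rho_1,c_1}=\Lambda^S_{\rho_2,c_2}$, then $\rho_1=\rho_2$ and $c_1=c_2$ in $\Omega$.
\end{Theorem}

We deduce this from a result with sources and receivers in a small open set.

\begin{Theorem}\label{Th:int}
Let $(\rho_1,c_1)$ be admissible, let $(\rho_2,c_2)$ be any medium, and let $V_0\subset\Omega$ be open and nonempty. Let $u_j^f$ solve $(\rho_j\p_t^2+A_j)u=f$ with zero initial and Dirichlet data. If $u_1^f=u_2^f$ on $(0,\infty)\times V_0$ for all $f\in C_0^\infty((0,\infty)\times V_0;\R^2)$, then the media coincide in $\Omega$.
\end{Theorem}

Call a medium \emph{separated} if $\Gamma(x,p)$ has distinct eigenvalues for all $x\in\overline\Omega$ and real $p\neq0$. This is the assumption under which the $qP$ Finsler metric is constructed in \cite{dHILS}.

\begin{Corollary}\label{Co:generic}
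The separated media contain a $C^\infty$-open and dense subset, each member of which is determined by $\Lambda^S_{\rho,c}$ among all media, for every $S$.
\end{Corollary}

\begin{Remark}
A crystal of square symmetry, in any orientation, is nondegenerate exactly when the numbers $0$, $(c_{1111}-c_{1212})^2$ and $(c_{1122}+c_{1212})^2$, computed in its own frame, are distinct. The anisotropy may be arbitrarily strong. The rays may be trapped or have conjugate points, and the $qS$ slowness curve need not be convex.
\end{Remark}

\begin{Remark}
The results are two-dimensional. In three dimensions the proof of Lemma~\ref{Le:Carleman} breaks down at acoustic axes. Isotropic tensors are degenerate, so the first medium may be isotropic at isolated points but not on an open set.
\end{Remark}

\subsubsection{Outline of the proofs of the main results}

Section~\ref{Se:algebra} treats a homogeneous medium. We show that no perturbation of the form $e^{-i\zeta\cdot x}\delta$, $\zeta\in\C^2\setminus0$, is invisible to all pairs of plane waves. Moreover, it is enough to use pairs whose wave vectors are nearly parallel to $\zeta$.

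Theorem~\ref{Th:int} is proved in Section~\ref{Se:proof}. Suppose that the media begin to differ at the edge of a known region. We multiply their difference by an exponential weight and find a point of phase space where it concentrates. We then test it there with a pair of wave packets. The difficult case is rapid oscillation along the edge, for which one of the packets has to come from the unknown side. The intertwining operator supplies this packet, and a small tilt of the weights gives Carleman estimates even if the edge is concave.

Two analytic lemmas are postponed to Section~\ref{Se:lemmas}. Section~\ref{Se:boundary} recovers the Taylor series at the boundary and proves Theorem~\ref{Th:DN}.

\subsection{Background and related work}

\subsubsection{Inverse problems for elastic waves}

For the scalar wave equation, uniqueness without geometric assumptions follows from the boundary control method of Belishev and Kurylev \cite{BK,KKL} and Tataru's theorem \cite{Ta}. That method needs waves and unique continuation to travel at the same speed, which fails in general for systems with two speeds.

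For isotropic media, uniqueness was proved under conditions on the rays in \cite{Ra,SUV}. For recent results in three dimensions without such conditions, see \cite{OA} on the static problem and \cite{DDDZ} on the dynamic one. In the anisotropic case, piecewise analytic and piecewise constant media are treated in \cite{dHNZ,CNO}. Some parameters of transversely isotropic media are recovered under convex foliation conditions in \cite{dHUV}. Perturbations of a homogeneous isotropic solid are studied in \cite{LMOSZ}, and travel times in elliptically anisotropic planar media in \cite{ISS}.

The closest work is that of Ilmavirta, Salo, Schl\"uter and Windisch \cite{ISSW}. They determine the boundary values of $(\rho,c)$ for generic pairs of media, and they record the conjecture that generic media are determined in the interior. Corollary~\ref{Co:generic} proves this conjecture for separated planar media. We know of no earlier global uniqueness theorem for general smooth anisotropic stiffness tensors.

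\subsubsection{Methods}

The use of the algebraic geometry of slowness surfaces in inverse problems is due to \cite{dHILV}; see also \cite{ISSW}. The intertwining operator expresses the basic observation of the boundary control method, that the data determine inner products of waves. Our Carleman estimate and complex wave packets are versions of H\"ormander's constructions \cite[Chapters 26 and 28]{Ho}, combined with Gaussian beams \cite{Ral}. The wave packet transform is of the type used in \cite{CF}, and Section~\ref{Se:boundary} uses Stroh's formalism \cite{St}.

\section{From elasticity to plane quartics}\label{Se:algebra}

Until Subsection~\ref{Se:generic}, $(\rho,c)$ is constant and nondegenerate. We put
\[
\chi(p,\lambda)=\det(\Gamma(p)-\lambda)=\lambda^2-T(p)\lambda+D(p),\qquad
\Sigma=\{P\in\C^2:\chi(P,1)=0\}.
\]
Three facts follow at once from nondegeneracy. The forms $T$ and $D$ have no common root. The entries of the trace-free part of $\Gamma$ have no common factor. The eigenvalues of $\Gamma(p)$ are distinct for real $p\ne0$, because a real root of $\Delta\geq0$ would be multiple.

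The projective closure of the slowness curve $\Sigma$ is smooth. At infinity this holds because $D$ has simple roots. At an affine singular point, $\chi=P\cdot\nabla\chi=0$ gives $T=2$ and $\Delta=0$. Since $\chi=(1-T/2)^2-\Delta/4$, we would get $\nabla\Delta=0$, which is impossible. Thus $\Sigma$ is irreducible and contains no line.

\subsection{Pairs of plane waves}

Fix $\zeta\in\C^2\setminus0$, and use linear coordinates $(s,y)$ on $\C^2$ in which $\zeta=(1,0)$. A generic line $y=\mathrm{const}$ meets $\Sigma$ in four points if $D(\zeta)\neq0$, and in three points otherwise. The monodromy group $\mathcal G$ permutes these points transitively.

\begin{Lemma}\label{Le:mono}
One of the following holds.
\begin{enumerate}
\item[(a)] $\mathcal G$ is transitive on unordered pairs.
\item[(b)] $\zeta$ is a multiple of a real vector, and $\chi$ is invariant under a real linear reflection $\iota$ with $\iota\zeta=-\zeta$. The group $\mathcal G$ has two orbits on unordered pairs: the two pairs $\{P,\iota P\}$, and the other four.
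\end{enumerate}
\end{Lemma}

\begin{proof}
If (a) fails, there are four points and $\mathcal G$ preserves a partition of them into two pairs. Exchanging the points of each pair gives a birational involution $\iota$ of $\Sigma$. A smooth plane quartic is canonically embedded, so $\iota$ is projective. It preserves each line $y=\mathrm{const}$, and so $\iota(s,y)=(-s+ay+b,y)$. The sum of the four roots $s$ is then $2(ay+b)$. This determines $a$, and gives $b=0$ because $\chi$ is even. Hence the invariant partition is unique, and $\mathcal G$ is not the Klein four-group. It is therefore cyclic of order four or dihedral of order eight, and has the stated orbits.

The map $\iota$ preserves $T$ and $D$. Choose linear coordinates $p_\pm$, conjugate to each other on $\R^2$, with $T=p_+p_-$. Then $\iota(p_+,p_-)=(\alpha p_-,\alpha^{-1}p_+)$ for some $\alpha$, and $\iota\bar\iota=\operatorname{diag}(|\alpha|^2,|\alpha|^{-2})$ also preserves $D$. As $D$ is not a multiple of $T^2$, we have $|\alpha|=1$. Thus $\iota$ is real, and so is its eigenline $\C\zeta$.
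\end{proof}

Pairs of plane waves with a common frequency and total wave vector $\zeta$ are described by
\[
\Pi(\zeta)=\{(p_1,p_2,\lambda)\in\C^2\times\C^2\times\C:\ p_1+p_2=\zeta,\ \chi(p_1,\lambda)=\chi(p_2,\lambda)=0\}.
\]
If $\lambda$ is a simple eigenvalue of $\Gamma(p_j)$, let $q_j$ be an eigenvector and let $n_j$ be the gradient of this eigenvalue at $p_j$. Then $n_j\cdot p_j=2\lambda$. A point of $\Pi(\zeta)$ is \emph{regular} if both eigenvalues are simple and $n_1+n_2\neq0$. The set $\Pi(\zeta)$ is a smooth curve near such a point.

\begin{Lemma}\label{Le:base}
Every irreducible component of $\Pi(\zeta)$ is a curve, all but finitely many of its points are regular, and it contains a point $(\theta\zeta,(1-\theta)\zeta,\lambda)$ with $0<\theta<1$. If $\zeta$ is real, this point can be chosen real and regular, with $\theta n_1=(1-\theta)n_2$.
\end{Lemma}

\begin{proof}
The set is given by two equations in three unknowns, so it has no isolated points. Its points with $\lambda\neq0$ are
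\begin{equation}\label{eq:chord}
(\omega P,-\omega P',\omega^2),\qquad P,P'\in\Sigma,\quad P-P'=\zeta/\omega .
\end{equation}
Each line $y=\mathrm{const}$ contributes finitely many of them. If $n_1+n_2=0$, then $n_1\cdot\zeta=n_1\cdot p_1-n_2\cdot p_2=0$, so the line is tangent to $\Sigma$. Only finitely many lines are tangent to $\Sigma$ or meet $\Sigma\cap\{\Delta=0\}$.

A component inside $\{\lambda=0\}$ exists only if $D(\zeta)=0$, and it is then the \emph{static line} $\{(\theta\zeta,(1-\theta)\zeta,0):\theta\in\C\}$. Its points with $\theta\neq0,1$ are regular, since $T(\zeta)\neq0$ and $n_1+n_2=\nabla D(\zeta)/T(\zeta)$.

The other components come from the orbits of $\mathcal G$ on ordered pairs $(P,P')$. In case (a) there are at most two, exchanged by $p_1\leftrightarrow p_2$. Both contain $(\zeta/2,\zeta/2,\lambda)$, where $\lambda$ is a nonzero eigenvalue of $\Gamma(\zeta/2)$. In case (b) the line $\C\zeta$ meets $\Sigma$ in four distinct real points $\pm P_1,\pm P_2$, with $P_2\in\R_+P_1$. Up to order, every orbit contains $(P_1,-P_1)$ or $(P_1,-P_2)$, and these give the required points.

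Let $\zeta$ be real. If $\theta=1/2$, then $n_1=n_2\neq0$. Otherwise we are in case (b). The eigenvalues are invariant under $-\iota$, so $n_1$ and $n_2$ annihilate the fixed line of $\iota$. Also $\theta n_1\cdot\zeta=2\lambda=(1-\theta)n_2\cdot\zeta>0$. This proves the last claim.
\end{proof}

\subsection{Absence of invisible perturbations}

Let $\delta=(\delta\rho,\delta c)\in\C^7$, where $\delta c$ has the symmetries of a stiffness tensor. At a regular point of $\Pi(\zeta)$ we define, up to a nonzero factor, the linear functional
\begin{equation}\label{eq:b}
b(\delta)=\delta c(q_1\otimes p_1,q_2\otimes p_2)+\lambda\,\delta\rho\;q_1\cdot q_2 .
\end{equation}

\begin{Proposition}\label{Pr:elliptic}
If $b(\delta)=0$ at infinitely many regular points of each component of $\Pi(\zeta)$, then $\delta=0$.
\end{Proposition}

\begin{proof}
The condition is algebraic, since $\adj(\Gamma(p_j)-\lambda)$ is a nonzero multiple of $q_j\otimes q_j$. So it holds at all regular points. Define the matrix $E(p',p)$ by $q'\cdot E(p',p)q=\delta c(q'\otimes p',q\otimes p)$, and consider the equation
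\begin{equation}\label{eq:Syl}
\Gamma(p-\zeta)X(p)-X(p)\Gamma(p)=E(p-\zeta,p)-\delta\rho\,\Gamma(p).
\end{equation}
It has a unique rational solution $X$, holomorphic where $\Gamma(p)$ and $\Gamma(p-\zeta)$ have no common eigenvalue. Near all but finitely many of the remaining points, we can write \eqref{eq:Syl} in holomorphic eigenbases. Each entry of $X$ is then a quotient whose denominator is a difference of eigenvalues. This denominator has the nonzero gradient $\pm(n_1+n_2)$ on its zero set, where the numerator is a multiple of $b(\delta)=0$. Hence $X$ is holomorphic off a finite set, and so it is a polynomial.

Let $X_k$ be its top homogeneous part. If $k\ge1$, the terms of degree $k+2$ in \eqref{eq:Syl} show that $X_k$ commutes with $\Gamma$. If $k\geq2$, the terms of degree $k+1$ give $(\p_\zeta\Gamma)X_k=[\Gamma,X_{k-1}]$. For real $p$, the diagonal entries in an eigenbasis read $(\p_\zeta\lambda_i)(X_k)_{ii}=0$. The analytic function $\p_\zeta\lambda_i$ is not identically zero, because $p\cdot\nabla\lambda_i(p)>0$ for all real $p\neq0$. Thus $X_k=0$, and we conclude that $X=X_1+X_0$.

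The entries of the trace-free part of $\Gamma$ are coprime quadratic forms. So a polynomial matrix of degree at most one that commutes with $\Gamma$ is scalar. In particular $X_1=(a\cdot p)I$ for some $a\in\C^2$. The terms of degrees $2$, $1$, $0$ in \eqref{eq:Syl} are
\begin{gather}
[\Gamma(p),X_0]-(a\cdot p)\p_\zeta\Gamma(p)=E(p,p)-\delta\rho\,\Gamma(p),\label{eq:two}\\
(a\cdot p)\Gamma(\zeta)-\p_\zeta\Gamma(p)X_0=-E(\zeta,p),\qquad \Gamma(\zeta)X_0=0.\label{eq:one}
\end{gather}
By \eqref{eq:two}, $[\Gamma,X_0]$ is symmetric. Hence $X_0+X_0^{\top}$ commutes with $\Gamma$, and $X_0=\alpha I+\beta J$, where $J$ is the rotation by $\pi/2$. If $\Gamma(\zeta)$ is invertible, then $X_0=0$. If not, then $T(\zeta)\neq0$, and taking the trace of $\Gamma(\zeta)X_0=0$ gives $\alpha=0$ and then $\beta=0$.

Suppose that $a\neq0$, and choose $q_0\neq0$ with $a\cdot q_0=0$. The vector $E(\zeta,p)q$ is symmetric in $(p,q)$. By \eqref{eq:one} so is $(a\cdot p)\Gamma(\zeta)q$, and therefore $\Gamma(\zeta)q_0=0$. Likewise \eqref{eq:two} shows that $(a\cdot p)\,q\cdot\p_\zeta\Gamma(p)q$ is symmetric in $(p,q)$. Therefore
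\[
q_0\cdot\p_p\Gamma(\zeta)q_0=q_0\cdot\p_\zeta\Gamma(p)q_0=0\quad\text{for all }p.
\]
As $\adj\Gamma(\zeta)$ is a multiple of $q_0\otimes q_0$, the vector $\zeta$ is a multiple root of $D$, a contradiction.

Thus $X=0$. Taking $p=\zeta$ in \eqref{eq:Syl} gives $\delta\rho=0$, and then $\delta c(q\otimes p,q\otimes p)=0$ for all $p,q$. Every complex symmetric $2\times2$ matrix is the symmetric part of some $q\otimes p$, so $\delta c=0$.
\end{proof}

\subsection{Generic media}\label{Se:generic}

\begin{proof}[Proof of Corollary~\ref{Co:generic}, assuming Theorem~\ref{Th:DN}]
We check that, among separated tensors, the degenerate ones have codimension at least two. The form $D(p)$ is a positive multiple of $c^{-1}(Jp\otimes Jp,Jp\otimes Jp)$, which depends linearly and surjectively on $c^{-1}$. A positive quartic with a multiple root is a square, and squares have codimension two.

Next identify $\R^2$ with $\C$. There are linear coordinates $(k,k',\beta,\gamma)\in\R^2\times\C^2$ on stiffness tensors in which the eigenvalues of $\rho\Gamma(p)$ are
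\[
k'|p|^2+\Re(\beta p^2)\pm|\gamma p^2+\beta|p|^2+k\bar p^2|,\qquad k>0.
\]
In the variable $z=p/\bar p$, the roots of $\Delta$ are the roots $z_1,z_2$ of $\gamma z^2+\beta z+k$ and their reflections in the unit circle. Separation means $|z_i|\neq1$. So a multiple root requires $z_1=z_2$ or $z_1=1/\bar z_2$. If $\beta\neq0$, a common root of $T$ and $\Delta$ leaves finitely many values for $\gamma$. All these conditions have codimension two.

The degenerate set is semialgebraic and relatively closed. By transversality, an open dense set of separated media is degenerate at only finitely many points of $\overline\Omega$. Theorem~\ref{Th:DN} applies to these media.
\end{proof}

\section{Proof of Theorem~\ref{Th:int}}\label{Se:proof}

Let $L_j$ be the Dirichlet realization of $\rho_j^{-1}A_j$ in $L^2(\Omega,\rho_j\,dx;\C^2)$, and put $\delta=(\rho_1-\rho_2,c_1-c_2)$. We call an open set $V\subset\Omega$ \emph{known} if $\delta=0$ on $V$ and
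\[
(L_1+\sigma^2)^{-1}f=(L_2+\sigma^2)^{-1}f\quad\text{on }V,\qquad f\in L^2(V),\ \sigma>0 .
\]
The main step is the following local statement.

\begin{Proposition}\label{Pr:local}
Let $V$ be known, and let $x_0\in\Omega$ lie on the boundary of an open disc contained in $V$. If the first medium is nondegenerate at $x_0$, then $\delta=0$ near $x_0$.
\end{Proposition}

By continuity the media agree at $x_0$, so both are nondegenerate nearby. After a rigid motion, $x_0=0$ and $V$ contains $\{x_1<-\kappa x_2^2\}$ near $0$, for some $\kappa>0$. We replace $x_1$ by $x_1+2\kappa x_2^2$ and keep the Cartesian components of the displacement. This change preserves area, and its differential at $0$ is the identity. In the new coordinates,
\begin{equation}\label{eq:V}
\Omega\setminus V\subset\{x_1\geq\kappa x_2^2\}\quad\text{near }0 .
\end{equation}
We write $\Gamma_j(x,p)$ for the principal symbol of $L_j$ in these coordinates. Section~\ref{Se:algebra} will be applied to $\Gamma=\Gamma_1(0,\cdot)=\Gamma_2(0,\cdot)$.

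\subsection{The intertwining operator}

By uniqueness for the Stieltjes transform, the spectral measures of $L_1$ and $L_2$ have the same matrix elements on $L^2(V)$. Therefore
\[
U\Big(\sum_kF_k(L_1)f_k\Big)=\sum_kF_k(L_2)f_k,\qquad f_k\in L^2(V),\quad F_k\text{ bounded Borel},
\]
defines an isometry between two reducing subspaces. We extend it by zero on the orthogonal complement. Then $\|U\|\le1$, $UL_1\subset L_2U$, and both $U$ and $U^*$ are the identity on $L^2(V)$. In particular $Uf=f$ on $V$ for every $f$, and
\begin{equation}\label{eq:UI}
(U-I)f=(U-I)(1_{\Omega\setminus V}f).
\end{equation}

We use the following case of the theorem of Tataru, H\"ormander and Robbiano--Zuily \cite{Ta,Ho2,RZ}. Let a scalar operator have smooth coefficients independent of $t$, and let its principal symbol $\pi(x,\omega,\xi)$ be nonzero for $\omega=0$, $\xi\in\R^2\setminus0$. Then local unique continuation holds across a smooth hypersurface with conormal $(\sigma,n)$, provided that for all real $\xi$ the polynomial $z\mapsto\pi(x,z\sigma,\xi+zn)$ has no multiple root on the positive imaginary axis. (The pseudoconvexity condition is then void.) The underlying Carleman estimate absorbs time-independent terms of lower order. So the theorem also holds for systems with scalar principal part, as in \cite{EINT}.

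Applying the cofactor operator to $\p_t^2+L_j$ gives such a system, with $\pi=\det(\Gamma_j(x,\xi)-\omega^2)$. The condition holds at $x=0$ for $\sigma=0$ and all $n\neq0$, because $D$ has simple roots. By compactness there is $\gamma>0$ such that, near $0$,
\begin{equation}\label{eq:UC}
\p_t^2+L_j\text{ has unique continuation across all surfaces with }|\sigma|\leq\gamma|n| .
\end{equation}

\begin{Lemma}\label{Le:U}
There is $C_0\geq1$ such that, for $x$ near $0$ and small $d>0$ with $0\leq x_1\leq d$,
\[
\|Uf\|_{L^2(B(x,d))}\leq C\|f\|_{L^2(B(x,C_0d))}.
\]
\end{Lemma}

\begin{proof}
It suffices to show that $Uf=0$ on $B(x,d)$ if $f=0$ on $B(x,C_0d)$. The point $x'=x-2de_1$ lies in $V$. Put $t_0=6d/\gamma$. If $C_0$ is large, finite speed of propagation shows that $\cos(t\sqrt{L_1})f$ vanishes near $\{x'\}\times[-t_0,t_0]$. So does
\[
u(t)=\cos(t\sqrt{L_2})Uf=U\cos(t\sqrt{L_1})f.
\]
Mollification in $t$ makes $u$ smooth. We apply \eqref{eq:UC} to the surfaces $|\,\cdot-x'|=a+a'(1-t^2/t_0^2)$, $|t|\leq t_0$, where $a>0$ is small and $a'$ increases from $0$ to $3d$. This gives $u(0)=0$ on $B(x',3d)\supset B(x,d)$.
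\end{proof}

\subsection{Probes}

We say that $(\theta,\beta)\in\R^2$ is \emph{allowed} if
\begin{equation}\label{eq:allowed}
0<\theta<1,\qquad (C_0+1)|\beta|<(1-\theta)/4 .
\end{equation}
Below, $\p_1\chi$ is the derivative of $\chi$ in the first component of $p$.

\begin{Definition}\label{De:probe}
Let $\zeta_0=\xi_0+i\eps_0e_1\neq0$, with $\xi_0\in\R^2$ and $\eps_0\geq0$. A \emph{probe} at $\zeta_0$ is a regular point $(p_1,p_2,\lambda)$ of $\Pi(\zeta_0)$, together with an allowed vector $y_1$ and the vector $y_2=e_1-y_1$, such that the following holds for $j=1,2$.
\begin{enumerate}
\item If $\eps_0>0$: we have $\Im p_j=\eps_0y_j$, and $\p_1\chi\neq0$ at every zero $p$ of $\chi(\cdot,\lambda)$ with $\Im p=\eps_0y_j$.
\item If $\eps_0=0$: the point is real, $n_1$ and $n_2$ are linearly independent, and $n_1\cdot y_1=n_2\cdot y_2=:\nu$. Moreover $\p_1\chi\neq0$ at every real zero of $\chi(\cdot,\lambda)$ where $y_j\cdot\nabla_p\chi+\nu\p_\lambda\chi=0$.
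\end{enumerate}
\end{Definition}

In both cases $p_j$ is itself one of the zeros in question, so $n_j\cdot e_1\neq0$.

\begin{Lemma}\label{Le:probes}
At every $\zeta_0$ there are finitely many probes whose functionals \eqref{eq:b} have trivial common kernel.
\end{Lemma}

\begin{proof}
By Proposition~\ref{Pr:elliptic}, it suffices to find probes at infinitely many points of each component of $\Pi(\zeta_0)$. We look near the point given by Lemma~\ref{Le:base}. Let $P_1,\dots,P_M$ be the points of $\Sigma$ where $\p_1\chi=0$.

Let $\eps_0>0$, and put $y_j=\Im p_j/\eps_0$. Then $y_1$ is close to $\theta e_1$, hence allowed. On the static line, (1) holds because $D$ has simple roots. On any other component, take a small disc of regular points of the form \eqref{eq:chord}. Condition (1) fails only where $\Im(\omega P_m-p_j)=0$ for some $m$ and $j$. If this held on an open subset of the disc, the holomorphic function $\omega P_m-p_j$ would be constant. The nonconstant point $p_j/\omega\in\Sigma$ would then move on a line, which is impossible. So (1) holds on a dense subset of the disc.

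Let $\eps_0=0$. The real points near the chosen point form an analytic arc. On this arc $n_j\cdot e_1$ vanishes only finitely often. If $n_1$ and $n_2$ were parallel along the arc, the tangents to $\Sigma$ at $P$ and $P'$ would be parallel, and $P-P'$ would be constant. Then $\Sigma$ would be invariant under a real translation, although its real part is compact and nonempty. Hence, except at isolated points, $n_1$ and $n_2$ are independent and $n_j\cdot e_1\ne0$.

The condition $n_1\cdot y_1=n_2\cdot y_2$ says that $y_1=(\theta',\beta)$ lies on the line $(n_1+n_2)\cdot y_1=n_2\cdot e_1$. This line misses the origin, and it passes near $\theta e_1$ by Lemma~\ref{Le:base}. The last condition in (2) fails only if $n_1\cdot y_1=\pm a\beta$, where $(0,a)$ is the gradient of the eigenvalue at one of the real points $\omega P_m$. These equations define finitely many lines through the origin. So they exclude only finitely many $y_1$.
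\end{proof}

A probe can be deformed. Since $n_1+n_2\neq0$, the implicit function theorem gives functions
\begin{equation}\label{eq:deform}
p_1(x,\zeta),\qquad p_2(x,\zeta)=\zeta-p_1(x,\zeta),\qquad\lambda(x,\zeta)
\end{equation}
near $(0,\zeta_0)$ that extend it, such that $\lambda$ is a simple eigenvalue of $\Gamma_j(x,p_j)$ for $j=1,2$. They are smooth in $x$ and holomorphic in $\zeta$. If $\eps_0=0$, we take them real for real $\zeta$, with $\p p_j/\p\zeta_1=y_j$ at $(0,\zeta_0)$. This is possible because $n_1\cdot y_1=n_2\cdot y_2$. In both cases $\eps^{-1}\Im p_j(x,\xi+i\eps e_1)\to y_j$ as $(x,\xi,\eps)\to(0,\xi_0,\eps_0)$.

We next state the two analytic lemmas. Fix a probe and constants $r,K>0$, and put
\[
\ell=r/K,\qquad Q=\{|x_1|<\ell,\ |x_2|<2\sqrt{\ell/\kappa}\}.
\]
Consider a sequence of data $(\tau,\mu,x_*,p_j,\lambda,y_j)$, whose index we suppress, and write
\[
\eps=\tau/\mu,\qquad \varphi_j(x)=y_j\cdot x-Kx_1^2/4,\qquad \mathcal P_j=A_j-\mu^2\lambda\rho_j .
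\]
We call the sequence \emph{adapted} if:
\begin{itemize}
\item $\mu\geq\tau\to\infty$, $\log\mu=o(\tau)$ and $x_*\to0$;
\item $\eps,p_j,\lambda,y_j$ converge, and lie within distance $r$ of $\eps_0$ and of the corresponding values of the probe;
\item $\lambda$ is an eigenvalue of $\Gamma_j(x_*,p_j)$, and $\Im p_j=\eps\nabla\varphi_j(x_*)$.
\end{itemize}
Note that $e^{-a\tau}=O(\mu^{-\infty})$ for every $a>0$. The following lemmas hold for all small $r$, all $K\geq K_0(r)$, and all sufficiently late terms of an adapted sequence.

\begin{Lemma}\label{Le:Carleman}
For $w\in C_0^\infty(Q;\C^2)$ we have $\|e^{-\tau\varphi_j}w\|_{L^2}\leq C\|e^{-\tau\varphi_j}\mathcal P_jw\|_{H^2}$.
\end{Lemma}

\begin{Lemma}\label{Le:packet}
There are functions $v_j=e^{-\tau\varphi_j}e^{i\mu\Psi_j}a_j$, supported in any prescribed disc around $0$, such that $e^{\tau\varphi_j}\mathcal P_jv_j=O(\mu^{-\infty})$ in $C^\infty$, and:
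\begin{enumerate}
\item $\Psi_j$ and $a_j$ are bounded in $C^\infty$, and $a_j(x_*)$ tends to an eigenvector $q_j$ for the limiting data;
\item $\Psi_j(x_*)=0$, $\nabla\Psi_j(x_*)=\Re p_j+o(\mu^{-1/2})$, and $\Psi_j''(x_*)$ has a limit that depends only on $K$ and the limiting data;
\item on the supports, $\Im\Psi_j\geq-1/\mu$ and $\Im(\Psi_1+\Psi_2)\geq c_0|x-x_*|^2-1/\mu$, with $c_0>0$.
\end{enumerate}
\end{Lemma}

\subsection{Concentration of the difference}\label{Se:conc}

From now on suppose, for a contradiction, that $0\in\supp\delta$. For large $K$ put
\[
\varphi(x)=x_1-Kx_1^2/2,\qquad g=e^{-\tau\varphi}\vartheta_0(x_1)\delta ,
\]
where $\vartheta_0$ is smooth, equals $1$ for $x_1\leq1/(4K)$ and vanishes for $x_1\geq1/(2K)$. By \eqref{eq:V} we may regard $g$ as an element of $C_0^\infty(B(0,1);\C^7)$, and $\varphi\geq3x_1/4\geq3\kappa x_2^2/4$ on its support. Let $G_\mu(x)=\frac{\mu}{2\pi}e^{-\mu|x|^2/2}$ and $\mu(\xi)=(\tau^2+|\xi|^2)^{1/2}$. Define
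\[
Wg(x,\xi)=\big((e^{i\xi\cdot}g)*G_{2\mu(\xi)}\big)(x),\qquad
m=\max_{x,\xi}\mu(\xi)^6|Wg(x,\xi)| .
\]
Let $(x_*,\xi_*)$ be a maximum point, and set $\mu=\mu(\xi_*)$ and
\[
g^\sharp(z)=m^{-1}\mu^6(e^{i\xi_*\cdot}g)(x_*+\mu^{-1/2}z).
\]

\begin{Lemma}\label{Le:conc}
Fix $K$ and let $\tau\to\infty$. Then $\|g\|_{C^3}\leq Cm$, $m\geq e^{-o(\tau)}$, $\log\mu=o(\tau)$ and $x_*\to0$. Along a subsequence, $(\xi_*+i\tau e_1)/\mu$ tends to a unit vector $\zeta_K$, and $g^\sharp$ tends in $\mathcal S'$ to a distribution $g_\infty\neq0$.
\end{Lemma}

\begin{proof}
We have $\hat g(-\xi)=\int Wg(x,\xi)\,dx$. Splitting the integral at $|x|=2$ gives
\[
|\hat g(-\xi)|\leq Cm\mu(\xi)^{-6}+Ce^{-\mu(\xi)}\|g\|_\infty.
\]
Fourier inversion yields $\|g\|_{C^3}\leq Cm$ for large $\tau$. Since $0\in\supp\delta$, it follows that $m\geq e^{-o(\tau)}$.

Integration by parts gives $|Wg(x,\xi)|\leq C\tau^{14}\mu(\xi)^{-7}$. Hence $\mu\leq C\tau^{14}/m$, and $\log\mu=o(\tau)$. Outside any neighbourhood of $x=0$ we have $|Wg|\leq Ce^{-a\tau}$ for some $a>0$. Therefore $x_*\to0$.

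If $|\eta|\leq\sqrt\mu/2$ and $\xi=\xi_*+\sqrt\mu\,\eta$, then $2\mu(\xi)\geq\mu$. So $G_\mu$ is the convolution of $G_{2\mu(\xi)}$ with a probability measure, and $|(e^{i\eta\cdot}g^\sharp)*G_1|\leq2^6$. For the other $\eta$, this quantity is at most $\|g^\sharp\|_\infty\leq C\mu^6\leq C|\eta|^{12}$. By the inversion formula for the windowed Fourier transform, $g^\sharp$ is bounded in $\mathcal S'$. Every limit is nonzero, because $|(g^\sharp*G_2)(0)|=1$.
\end{proof}

\subsection{Local uniqueness}

\begin{proof}[Proof of Proposition~\ref{Pr:local}]
We first fix the parameters. Let $\zeta_0$ be an accumulation point of $\zeta_K$ as $K\to\infty$. Choose probes at $\zeta_0$ by Lemma~\ref{Le:probes}, and then a small $r$ and a constant $K_0$ that serve for all of them. Finally fix $K\geq K_0$ with $\zeta_K$ very close to $\zeta_0$. In particular we require that the functionals $b$ of the deformed probes \eqref{eq:deform} at $(0,\zeta_K)$ still have trivial common kernel. We shall prove that $b(g_\infty)=0$ for each of them, which contradicts Lemma~\ref{Le:conc}.

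Fix one probe and $\eta\in\R^2$. Along the sequence of Lemma~\ref{Le:conc}, evaluate \eqref{eq:deform} at $x_*$ and
\[
\zeta=\mu^{-1}\big(\xi_*+\sqrt\mu\,\eta+i\tau\nabla\varphi(x_*)\big)\longrightarrow\zeta_K .
\]
Put $y_j=\eps^{-1}\Im p_j+\frac K2(x_*)_1e_1$. This is an adapted sequence, and $\varphi_1+\varphi_2=\varphi$. Write $y_1=(\theta,\beta)$. As $r$ is small, \eqref{eq:allowed} holds with a uniform margin, and
\begin{equation}\label{eq:weights}
\varphi_1\geq\beta x_2,\qquad \varphi_2\geq\tfrac12(1-\theta)x_1-\beta x_2\qquad\text{for }0\leq x_1\leq\ell .
\end{equation}
Let $d=\ell/(4C_0+4)$, and take $v_1,v_2$ from Lemma~\ref{Le:packet}, supported in $B(0,d/2)$.

\emph{An exact solution in the first medium.} The operator $\mathcal P_1$ equals its transpose. By Lemma~\ref{Le:Carleman} and the Hahn--Banach theorem, there is $u$ with $\mathcal P_1u=0$ in $Q$ and $e^{\tau\varphi_1}(u-v_1)=O(\mu^{-\infty})$ in $H^{-2}(Q)$. Interior elliptic estimates for the conjugated operator lose only powers of $\mu$. Hence
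\begin{equation}\label{eq:u}
e^{\tau\varphi_1}(u-v_1)=O(\mu^{-\infty})\quad\text{in }C^\infty(Q).
\end{equation}
In particular, each derivative of $e^{\tau\varphi_1}u$ is locally bounded by a power of $\mu$.

\emph{Transfer to the second medium.} Let $\vartheta_1\in C_0^\infty(Q)$ equal $1$ on the box $Q'=\{|x_1|\leq\ell/2,\ |x_2|\leq\frac32\sqrt{\ell/\kappa}\}$. Put
\[
w=(U-I)(\vartheta_1u),\qquad \mathcal L=\{\kappa x_2^2\leq x_1\leq d\}.
\]
For $x\in\mathcal L$ we have $B(x,C_0d)\subset Q'$, so $(L_1-\mu^2\lambda)(\vartheta_1u)$ vanishes on this disc. By Lemma~\ref{Le:U}, $(L_2-\mu^2\lambda)U(\vartheta_1u)$ vanishes on $B(x,d)$. Therefore
\begin{equation}\label{eq:w}
\mathcal P_2w=(\mathcal P_1-\mathcal P_2)u\quad\text{on }\bigcup_{x\in\mathcal L}B(x,d),\qquad w=0\quad\text{on }V .
\end{equation}
By \eqref{eq:UI}, Lemma~\ref{Le:U} and \eqref{eq:weights},
\[
\|w\|_{L^2(B(x,d))}\leq C\|u\|_{L^2(B(x,C_0d)\setminus V)}\leq Ce^{-\tau\beta x_2+\tau C_0|\beta|d},\qquad x\in\mathcal L .
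\]
The right side of \eqref{eq:w} vanishes on $V$, so it and its derivatives obey the same bound up to powers of $\mu$. By ellipticity, so do the derivatives of $w$ on $B(x,d/2)$. Using \eqref{eq:weights} again, on $\mathcal L\cap\{x_1\geq d/2\}$ we obtain
\begin{equation}\label{eq:far}
|\p^\alpha(e^{-\tau\varphi_2}w)|\leq\mu^{C_\alpha}\exp\Big(-\tau d\Big[\frac{1-\theta}4-(C_0+1)|\beta|\Big]\Big)=m\,O(\mu^{-\infty}).
\end{equation}
The last step uses \eqref{eq:allowed} and Lemma~\ref{Le:conc}.

Let $\vartheta_2(x_1)$ equal $1$ for $x_1\leq d/2$ and $0$ for $x_1\geq d$. Restricted to the open set in \eqref{eq:w}, the function $\vartheta_2w$ is smooth and supported in $\mathcal L\subset Q$. Since $\varphi_1+\varphi_2=\varphi$, the $H^2$ norm of $e^{-\tau\varphi_2}\vartheta_2(\mathcal P_1-\mathcal P_2)u$ is at most $\mu^C\|g\|_{C^3}$. Lemma~\ref{Le:Carleman} and \eqref{eq:far} now give
\[
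\|e^{-\tau\varphi_2}\vartheta_2w\|_{L^2}\leq\mu^Cm .
\]

\emph{Testing.} We pair \eqref{eq:w} with $v_2$ and obtain
\begin{equation}\label{eq:I}
\mathcal I:=\int\delta c(\nabla u,\nabla v_2)-\mu^2\lambda\,\delta\rho\;u\cdot v_2\,dx=\int w\cdot\mathcal P_2v_2\,dx=m\,O(\mu^{-\infty}).
\end{equation}
Here $\nabla$ is the Cartesian gradient, which agrees with the coordinate gradient at $0$. By \eqref{eq:u} we may replace $u$ by $v_1$. The integrand is then
\[
-\mu^2e^{i\mu(\Psi_1+\Psi_2)}b_x(g(x)),
\]
where the linear functionals $b_x$ are bounded in $C_0^\infty$ and $b_{x_*}\to b$.

Substitute $x=x_*+\mu^{-1/2}z$. By Lemma~\ref{Le:packet},
\[
e^{-i\xi_*\cdot(x-x_*)}e^{i\mu(\Psi_1+\Psi_2)}b_x\longrightarrow e^{i\eta\cdot z+iz\cdot Hz/2}\,b\quad\text{in }\mathcal S(\R^2_z),
\]
where $\Im H$ is positive definite and $H$ is independent of $\eta$. Hence
\[
\mathcal I=-m\mu^{-5}e^{-i\xi_*\cdot x_*}\Big(\big\langle b(g_\infty),e^{i\eta\cdot z+iz\cdot Hz/2}\big\rangle+o(1)\Big).
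\]
By \eqref{eq:I} the pairing vanishes for every $\eta$. So the Fourier transform of $e^{iz\cdot Hz/2}b(g_\infty)$ is zero, and $b(g_\infty)=0$.
\end{proof}

\subsection{Global uniqueness}

\begin{proof}[Proof of Theorem~\ref{Th:int}]
Taking $f=(\rho_1\p_t^2+A_1)u$ with $u\in C_0^\infty((0,\infty)\times V_0)$ shows that the two operators, and hence the media, agree on $V_0$. By the Laplace transform, $V_0$ is known. The union of a chain of known sets is known, so there is a maximal known set $V\supset V_0$.

Suppose that $V$ does not contain all nondegenerate points of the first medium. These points form a connected open set that meets $V$. So one of them, $x_0\notin V$, lies on the boundary of a disc contained in $V$. By Proposition~\ref{Pr:local}, $\delta=0$ on a small disc $B$ around $x_0$.

Let $R=(A_1+\sigma^2\rho_1)^{-1}-(A_2+\sigma^2\rho_2)^{-1}$. For every $f$, the function $e^{\sigma t}Rf$ solves the homogeneous wave equation in $\R\times B$. By \eqref{eq:UC}, if $Rf$ vanishes on $V$, then it vanishes on $V\cup B$. This applies to $f\in L^2(V)$. By the symmetry of $R$, it then applies to all $f\in L^2(V\cup B)$. Thus $V\cup B$ is known, which contradicts maximality. So $V$ is dense, and $\delta=0$.
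\end{proof}

\section{Proofs of Lemmas~\ref{Le:Carleman} and~\ref{Le:packet}}\label{Se:lemmas}

If $\eps_0=0$, the eigenvalues are real for real $p$, and so
\begin{equation}\label{eq:nu}
\eps^{-1}\Im\lambda=\nu+O(r)
\end{equation}
along an adapted sequence. If $\eps_0>0$, we take $r<\eps_0/2$.

\begin{proof}[Proof of Lemma~\ref{Le:Carleman}]
Put $h=1/\mu$ and $\chi_j(x,p)=\det(\Gamma_j(x,p)-\lambda)$. Multiply $h^2\mathcal P_j$ on the left by the operator with semiclassical symbol $\rho_j^{-1}\adj(\Gamma_j-\lambda)$, and conjugate by $e^{-\tau\varphi_j}$. The result is $f^w(x,hD)I+hR$, where
\[
f(x,\xi)=\chi_j(x,\xi-i\eps\nabla\varphi_j)
\]
and $R$ is uniformly bounded from the semiclassical Sobolev space $H^3_h$ to $L^2$.

Write $f=f_1+i\eps f_2$ with $f_1,f_2$ real. By \eqref{eq:nu}, both are polynomials in $\xi$ with uniformly bounded coefficients, and $f_1\geq|\xi|^4/C$ for large $\xi$. On $\overline Q$, the gradient $\nabla\varphi_j$ is within $2r$ of the vector $y_j$ of the probe. At $x=0$ and at the parameter values of the probe, the common zeros of $f_1$ and $f_2$ correspond, by $p=-\xi+i\eps_0y_j$, to the zeros considered in Definition~\ref{De:probe}.

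By compactness, for small $r$ and large $K$ we therefore have $|\p_1\chi_j|\geq c_0>0$ at all common zeros over $\overline Q$, with $c_0$ independent of $K$. There
\[
\{f_1,f_2\}=\tfrac K2|\p_1\chi_j|^2+\eps^{-1}\Im\big(\overline{\nabla_p\chi_j}\cdot\nabla_x\chi_j\big)\geq\tfrac K2c_0^2-C ,
\]
with $C$ independent of $K$. For $K$ large and fixed, it follows that
\[
M(f_1^2+f_2^2)+\{f_1,f_2\}\geq M^{-1}\langle\xi\rangle^8\quad\text{on }\overline Q\times\R^2
\]
for some $M$, uniformly along the sequence. Once $\tau\geq M$, we have $Mh\eps\leq\eps^2\leq1$. For $v\in C_0^\infty(Q)$, G\aa rding's inequality then gives
\begin{align*}
\|f^wv\|^2&=\|f_1^wv\|^2+\eps^2\|f_2^wv\|^2+\eps\big(i[f_1^w,f_2^w]v,v\big)\\
&\geq h\eps\Big(M\|f_1^wv\|^2+M\|f_2^wv\|^2+\big(\{f_1,f_2\}^wv,v\big)-Ch\|v\|^2_{H^4_h}\Big)\\
&\geq C^{-1}h^2\tau\|v\|^2_{H^4_h}.
\end{align*}
Since $\tau\to\infty$, the term $hR$ is absorbed. Taking $v=e^{-\tau\varphi_j}w$ proves the lemma.
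\end{proof}

\begin{proof}[Proof of Lemma~\ref{Le:packet}]
Let $\lambda_j(x,p)$ be the simple eigenvalue of $\Gamma_j$ that equals $\lambda$ at $(x_*,p_j)$, and write $z=x-x_*$. Since $n_j\cdot e_1\neq0$, the problem
\begin{equation}\label{eq:eik}
\lambda_j(x,\nabla\psi)=\lambda,\qquad\nabla\psi(x_*)=p_j,\qquad\psi|_{z_1=0}=(p_j\cdot e_2)z_2+iz_2^2/2
\end{equation}
has a unique formal power series solution at $x_*$. Its coefficients depend smoothly on the data. The transport equations for a simple eigenvalue are noncharacteristic for $z_1=0$ as well. So they have formal solutions whose leading term at $x_*$ is an eigenvector. By Borel's lemma we obtain $\psi$ and $a$, bounded in $C^\infty$, with
\begin{equation}\label{eq:WKB}
e^{-i\mu\psi}\mathcal P_j(e^{i\mu\psi}a)=\mu^2O(|z|^\infty+\mu^{-\infty}).
\end{equation}
Put $\Psi_j=\psi-i\eps(\varphi_j-\varphi_j(x_*))$. Then $\nabla\Psi_j(x_*)=\Re p_j$, and
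\[
\Im\Psi_j=\Im\psi-\Im p_j\cdot z+\eps Kz_1^2/4 .
\]
In each case below, $a_j$ is $a$ times a fixed cutoff supported near $0$.

\emph{Case 1: $\eps_0>0$.} The Hessian of $\psi$ at $x_*$ is bounded independently of $K$, and $\Im\p_2^2\psi(x_*)=1$. For large $K$ we get $\Im\Psi_j\geq c_0|z|^2$ near $x_*$. All claims now follow from \eqref{eq:WKB}.

\emph{Case 2: $\eps_0=0$ and $\tau\geq\mu^{1/3}$.} Let $p^0$ be the real vector near $p_j$ with $p^0\cdot e_2=\Re p_j\cdot e_2$ and $\lambda_j(x_*,p^0)=\Re\lambda$. Then $p^0-p_j=O(\eps)$. Let $\gamma_j$ be the ray of $\lambda_j$ through $(x_*,p^0)$, and let $\varrho_j$ be the distance to $\gamma_j$. The Gaussian beam construction \cite{Ral} gives a phase $\psi^0$ that solves \eqref{eq:eik}, with data $(p^0,\Re\lambda)$, to infinite order on $\gamma_j$. It satisfies $\Im\psi^0\geq c_1\varrho_j^2$ near $x_*$, with $c_1>0$ independent of $r$ and $K$.

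By smooth dependence on the data, we may choose $\psi=\psi^0+O(\eps)$ in $C^\infty$. Then
\[
\Im\Psi_j\geq c_1\varrho_j^2+\eps(Kz_1^2/4-C|z|^2),
\]
with $C$ independent of $K$. The ray is transversal to $z_1=0$, so $|z|^2\leq C(\varrho_j^2+z_1^2)$. Since $\eps\leq r$, for small $r$ and large $K$ we obtain
\begin{equation}\label{eq:beam}
\Im\Psi_j\geq c_2(\varrho_j^2+\eps|z|^2),\qquad c_2>0.
\end{equation}
Thus $|e^{i\mu\Psi_j}|\leq e^{-c_2\tau|z|^2}$, and the error from \eqref{eq:WKB} is $O(\tau^{-\infty})=O(\mu^{-\infty})$. The rays $\gamma_1,\gamma_2$ are transversal, because $n_1,n_2$ are independent. Hence $\varrho_1^2+\varrho_2^2\geq|z|^2/C$, which gives (3).

\emph{Case 3: $\eps_0=0$ and $\tau<\mu^{1/3}$.} Now $\eps=o(\mu^{-1/2})$. Let $\mu'=\mu\sqrt{\lambda/\Re\lambda}$. We use the Gaussian beam $e^{i\mu'\psi^0}a$, with amplitude a series in $1/\mu'$ whose transport equations are solved to infinite order on $\gamma_j$. Then \eqref{eq:WKB} holds for $\psi=(\mu'/\mu)\psi^0$, with $\varrho_j^\infty$ in place of $|z|^\infty$.

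Define $\Psi_j$ from this $\psi$ as before. Then $\nabla\Psi_j(x_*)=\Re p_j+O(\eps)$, and
\[
\Im\nabla\Psi_j(x_*)=\frac{\Im\lambda}{2\Re\lambda}\,p^0-\Im p_j+O(\eps^2).
\]
Let $n=\nabla_p\lambda_j(x_*,p^0)$, the tangent vector of the ray. We have $n\cdot p^0=2\Re\lambda$ and $n\cdot\Im p_j=\Im\lambda+O(\eps^2)$. So the component of $\Im\nabla\Psi_j(x_*)$ along the ray is $O(\eps^2)$, and the linear part of $\Im\Psi_j$ is $O(\eps\varrho_j+\eps|z|^2+\eps^2)$.

It follows that \eqref{eq:beam} holds up to an additive error $O(\eps^2)=o(1/\mu)$. The factor $e^{-c_2\mu\varrho_j^2}$ makes the error in the equation $O(\mu^{-\infty})$. The error due to the cutoff is exponentially small in $\tau$, up to powers of $\mu$, and so it is $O(\mu^{-\infty})$ too. The Hessian at $x_*$ differs from that of Case 2 by $O(\eps)=o(1)$, so (2) also holds.
\end{proof}

\section{Proof of Theorem~\ref{Th:DN}}\label{Se:boundary}

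Let $S'\subset S$ be an open arc on which the first medium is nondegenerate.

\begin{Lemma}\label{Le:jets}
If $\Lambda^S_{\rho_1,c_1}=\Lambda^S_{\rho_2,c_2}$, then $\delta$ vanishes to infinite order on $S'$.
\end{Lemma}

\begin{proof}
By the Laplace transform, the Dirichlet-to-Neumann maps of $A_j+\sigma^2\rho_j$ agree on $S$ for all $\sigma>0$. So solutions $u_j$ with Dirichlet data supported in $S$ satisfy
\begin{equation}\label{eq:Al}
\int_\Omega\delta c(\nabla u_1,\nabla u_2)+\sigma^2\delta\rho\;u_1\cdot u_2\,dx=0 .
\end{equation}
Fix $x_0\in S'$, and rotate so that the inner normal is $e_1$. Put $z=\sigma(x-x_0)$, take Dirichlet data $f_j(z_2)$ with $f_j\in C_0^\infty(\R;\C^2)$, and let $\sigma\to\infty$. The rescaled problems are uniformly coercive, also with the weight $e^{a|z|}$ for small $a>0$. After the boundary is flattened, their coefficients converge locally uniformly. Hence the solutions converge, in an exponentially weighted $H^1$ norm, to the solutions in $\{z_1>0\}$ with coefficients frozen at $x_0$. In particular the two frozen media have the same half-plane Dirichlet-to-Neumann map.

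\emph{Boundary values.} For a constant medium define $\mathsf A_{ik}=c_{i1k1}$, $\mathsf R_{ik}=c_{i1k2}$ and $\mathsf C_{ik}=c_{i2k2}$. The symmetries of $c$ give $\mathsf A^{-1}\mathsf Re_1=e_2$. The function $qe^{-sz_1-yz_2}$ is a solution exactly when $(q,(s\mathsf A+y\mathsf R)q)$ is an eigenvector, with eigenvalue $s$, of the Stroh matrix
\[
N(y)=\begin{pmatrix}-y\mathsf A^{-1}\mathsf R&\mathsf A^{-1}\\ \rho I-y^2(\mathsf C-\mathsf R^\top\mathsf A^{-1}\mathsf R)&-y\mathsf R^\top\mathsf A^{-1}\end{pmatrix}.
\]
The eigenvalues of $N_1(y)$ are thus the $s$ with $(s,y)\in\Sigma$, the slowness curve of the first medium. At $y=0$ they are distinct numbers $\pm s_1,\pm s_2$, with $s_i>0$.

For small imaginary $y$, the decaying solutions of the two media have the same Cauchy data. So the plane spanned by the eigenvectors of $N_1(y)$ for the roots near $s_1,s_2$ is invariant under $N_2(y)$. By analytic continuation, the same holds for every pair of roots in the $\mathcal G$-orbit of this pair. By Lemma~\ref{Le:mono} with $\zeta=e_1$, each root belongs to two such pairs. Hence $N_2(y)$ preserves every eigenline of $N_1(y)$, and the two matrices commute.

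At $y=0$ this gives $\mathsf A_2^{-1}=\alpha\mathsf A_1^{-1}$, where $\alpha=\rho_2/\rho_1$. Thus $N_2-\alpha N_1$ is block triangular, with diagonal blocks $-yZ$ and $-yZ^\top$, where $Z=\mathsf A_2^{-1}\mathsf R_2-\alpha\mathsf A_1^{-1}\mathsf R_1$. On the eigenline over a generic point $(s,y)\in\Sigma$, it acts as $-y$ times an eigenvalue of $Z$. Since $\Sigma$ is irreducible, this eigenvalue is the same at all such points. So $N_2-\alpha N_1$ and $Z$ are scalar matrices. But $Ze_1=(1-\alpha)e_2$. Hence $\alpha=1$, $Z=0$ and $N_1=N_2$, which means that $\delta(x_0)=0$.

\emph{Derivatives.} Let $k\geq1$, and suppose that all derivatives of $\delta$ of order less than $k$ vanish on $S'$. Then $\sigma^k\delta(x_0+z/\sigma)\to z_1^k\delta_k$ for some $\delta_k\in\R^7$, with the bound $C|z|^k$. We multiply \eqref{eq:Al} by $\sigma^k$, pass to the limit, and apply Plancherel's theorem in $z_2$.

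For small imaginary $y$, we may then insert $q_1e^{-P\cdot z}$ and $q_2e^{P'\cdot z}$, where $P=(s,y)$ and $P'=(s',y)$ lie on $\Sigma$ and $\Re s>0>\Re s'$. Since $\int_0^\infty z_1^ke^{-(s-s')z_1}dz_1\neq0$, we get $b(\delta_k)=0$ at the corresponding points \eqref{eq:chord}. These form arcs through the regular points given by Lemma~\ref{Le:base}, on every component of $\Pi(e_1)$. Proposition~\ref{Pr:elliptic} gives $\delta_k=0$. As $x_0\in S'$ was arbitrary, the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:DN}]
Push a compact subarc of $S'$ slightly outwards, to obtain a smooth domain $\widetilde\Omega$ with $V_0=\widetilde\Omega\setminus\overline\Omega\ne\emptyset$. Extend the first medium smoothly. If $V_0$ is thin, the extension is admissible. By Lemma~\ref{Le:jets}, the same values on $V_0$ extend the second medium smoothly.

Let $f\in L^2(V_0)$, and let $u$ solve $(A_1+\sigma^2\rho_1)u=f$ in $\widetilde\Omega$ with zero Dirichlet data. The trace of $u$ on $\p\Omega$ is compactly supported in $S'$. Replace $u$ in $\Omega$ by the solution for the second medium with the same trace. The tractions on $S'$ agree, so the new function solves the Dirichlet problem for the second medium in $\widetilde\Omega$. Thus $V_0$ is known in the sense of Section~\ref{Se:proof}, and the proof of Theorem~\ref{Th:int} gives $\delta=0$.
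\end{proof}

\end{document}
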